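\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\def\H{\mathcal{H}}
\def\K{\mathcal{K}}
\def\Sym{\mathcal{S}}
\def\E{\mathcal{E}}
\def\M{\mathcal{M}}
\def\Y{\mathcal{Y}}
\def\Z{\mathcal{Z}}
\def\B{\mathcal{B}}
\def\N{\mathcal{N}}
\def\C{\mathbb{C}}
\def\Tr{{\rm Tr}\,}
\def\one{\mathbf{1}}
\def\e{\varepsilon}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\begin{document}

\title{Removal of postselection and a noncommutative Le Cam--Birg\'e theory\\ with exponential error bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
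We prove that postselection can be removed from a measurement on $n$ copies of a quantum state. If the measurement succeeds with probability at least $e^{-L}$, an ordinary measurement on $12n$ copies obeys essentially the same error bounds, provided that these bounds survive a perturbation of $O(L)$ copies. The theorem turns families of incompatible tests into estimators with exponentially small error probability. It yields a quantum counterpart of the Le Cam--Birg\'e theorem for arbitrary models, and it determines the sample complexity of every connected model of well-conditioned states at every confidence level. It also shows that agnostic selection among $m$ mixed states needs only $O(\e^{-2}\log(m/\delta))$ copies, as in classical statistics. No constant depends on the dimension of the Hilbert space.
\end{abstract}

\section{Introduction}

Le Cam's theory of estimation has a local half and a global half. The local half, built on contiguity and local asymptotic normality, tells us what to do once the parameter is known up to $O(1/\sqrt n)$. The global half tells us how to get that close, and it assumes no smoothness at all. Given any family of probability measures, let $e^{H(x)}$ be the number of sets of Hellinger diameter $x$ needed to cover a subset of diameter $2x$. The method of Le Cam \cite{LeCam} and Birg\'e \cite{Birge83,Birge06} attains accuracy $O(r)$ with probability $1-\delta$ from
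\begin{equation}\label{eqn:classical}
 n=O\left(\sup_{x\ge r}\frac{H(x)}{x^2}+\frac{\log(1/\delta)}{r^2}\right)
\end{equation}
observations. One takes a net in the model, performs a test between every two distant points of the net, and reports a point that wins all of its tests. For large classes of models the bound cannot be improved \cite{Birge83,YangBarron}.

The local half now has a well-developed quantum counterpart. Kahn and Gu\c{t}\u{a} \cite{KahnGuta} proved local asymptotic normality in trace norm. Fujiwara and Yamagata \cite{FY20}, building on \cite{YFG}, introduced a square-root likelihood ratio and a notion of contiguity that cover singular models, and they later obtained a representation theorem \cite{FY23}. At the end of \cite{FY20} they asked how such local results can be used when the reference point is unknown, and they raised the question of strong consistency for collective measurements. These questions lead to the global half of the theory.

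The obstacle is easy to state. Any two quantum states can be tested against each other as well as classical theory would suggest. But the tests for different pairs do not commute, and each of them disturbs the sample on which the others are to be run. The difficulty is already present for a model of $m$ states, where one asks for accuracy $\e$ in trace distance and the classical answer is $O(\e^{-2}\log(m/\delta))$ \cite{Yatracos,DevroyeLugosi}. This order was known for pure states \cite{ChungLin} and for well-separated states \cite{BO,HarrowWinter}. For general mixed states, Chung and Lin \cite{ChungLin} obtained $O(\e^{-2}\log^3m\,\log(m/\delta))$. B\u{a}descu and O'Donnell \cite{BO} obtained $\tilde O(\e^{-2}\log^3m)$ even when the true state lies outside the model. They also pointed out that a bound linear in $\log m$ would permit a quantum state to be learned from a covering of its model, as in the classical case. To our knowledge, the best dimension-free bound in the literature is $O(\e^{-2}\log m\,\log(m/\delta))$. It follows from the recent work on shadow tomography by Jeronimo, Huang and Liu \cite{JHL}; see also \cite{GPSTW}, and see \cite{JHL} for an account of dimension-dependent bounds.

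Two separate losses have to be removed in order to reach \eqref{eqn:classical}. One is the extra factor of $\log m$. The other concerns $\delta$: repeating a procedure and taking a median multiplies the entropy term by $\log(1/\delta)$, whereas in \eqref{eqn:classical} the two are added.

We remove both losses by means of one general theorem. Observe that the classical method would survive if postselection were allowed: we could guess a point of the net, test only that point, and condition on its acceptance. Our main result (Theorem \ref{thm:main}) says that such postselection can be dispensed with, at the price of a constant factor in the number of copies. We draw three conclusions from it. First, any family of sufficiently robust tests can be combined into a single estimator (Theorem \ref{thm:selection}). Second, the bound \eqref{eqn:classical} holds for every quantum statistical model in the Bures distance (Theorem \ref{thm:LCB}), and it is optimal under a condition of the classical type (Theorem \ref{thm:lower}). Third, selection among $m$ states in trace distance is possible with the classical guarantee and the classical number of copies (Corollary \ref{cor:HS}).

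Several ingredients come from elsewhere. We use the almost i.i.d.\ states of Renner \cite{Renner}, the random purification of Tang, Wright and Zhandry \cite{TWZ}, and the detection of errors by symmetry \cite{Barenco}. Our first approximation is an integral version of the square-root measurement \cite{BeigiTomamichel}. It is analysed by telescoping a logarithm over the number of copies, an idea familiar from classical prediction \cite{YangBarron}; a related averaged measurement is used in \cite{JHL}. The subsequent correction is in the spirit of oblivious amplitude amplification \cite{BCCKS}. Sums of operators serve as a logical OR in \cite{HLM,BO}, and our pairwise tests combine \cite{FuchsCaves} with \cite{BaraudBirge}.

Section \ref{sec:almost} introduces the notion of robustness that we need. Section \ref{sec:main} contains the main theorem and its proof. In Section \ref{sec:tests} we pass from tests to estimators, and in Section \ref{sec:LCB} we prove the quantum Le Cam--Birg\'e theorem. Applications are given in Section \ref{sec:applications}, and open problems in Section \ref{sec:conclusion}. Two auxiliary facts and the remaining proofs are collected in the Appendix.

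\section{Almost i.i.d.\ states}\label{sec:almost}

Let $\H$ be a finite dimensional Hilbert space, let $\H'$ be a copy of it, and put $\K:=\H\otimes\H'$. We denote by $\Sym_n$ the symmetric subspace of $\K^{\otimes n}$, so that $\Sym_{n+k}\subset\Sym_n\otimes\Sym_k$. Tensor factors equal to the identity are omitted, $\one[\,\cdot\,]$ stands for a spectral projection, and logarithms are natural. For an operator $T$ on a single copy, $T^{(n)}$ is the sum of its $n$ translates. For a family $\{X_y\}$ and a set $\B$ of indices, we write $X_\B:=\sum_{y\in\B}X_y$.

Given a unit vector $\psi\in\K$, put $Q_\psi:=I-\proj\psi$. The observable $\N_\psi:=Q_\psi^{(n)}$ counts the copies that are not in the state $\psi$. We call these copies {\em defects}.

\begin{defn}\label{def:robust}
Let $\rho$ be a state on $\H$ with purification $\psi\in\K$, and let $h\ge0$. The {\em robust expectation} of a positive operator $X$ on $\H^{\otimes n}$ is
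\[
 [X]_{\rho,h}:=\max\left\{\langle\xi,X\xi\rangle \;\middle|\; \xi\in\Sym_n,\ \|\xi\|=1,\ \one[\N_\psi\le h]\,\xi=\xi\right\}.
\]
\end{defn}

Two purifications differ by a unitary on $\H'$, so the choice of $\psi$ is immaterial. The robust expectation is monotone and subadditive in $X$, it increases with $h$, and $[X]_{\rho,0}=\Tr\rho^{\otimes n}X$. The next lemma shows that Bernstein's bound on a moment generating function is robust, in that $h$ defects cost only a factor $e^h$.

\begin{lem}\label{lem:bernstein}
Let $T$ be an observable on $\H$ with $\|T\|\le1$, and let $0\le\lambda\le1/4$. Then
\[
 \left[e^{\lambda T^{(n)}}\right]_{\rho,h}\le\exp\left(h+n\lambda\,\Tr\rho T+3n\lambda^2\,\Tr\rho T^2\right).
\]
\end{lem}

The proof is in Appendix \ref{app:proofs}.

\section{Removal of postselection}\label{sec:main}

A finite family $\{N_y\}_{y\in\Y}$ of positive operators on $\H^{\otimes n}$ with $N_\Y\le I$ describes a measurement that may abort. Suppose that $N_\Y\ge e^{-L}I$. If we could condition on not aborting, a set $\B$ of outcomes would have probability at most $e^L\,\Tr\rho^{\otimes n}N_\B$. Our main theorem gives almost the same bound for a measurement that never aborts.

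\begin{thm}\label{thm:main}
Let $L\ge1$, and let $\{N_y\}_{y\in\Y}$ be a finite family of positive operators on $\H^{\otimes n}$ such that
\[
 e^{-L}I\le N_\Y\le I.
\]
Then there is a POVM $\{M_y\}_{y\in\Y}$ on $\H^{\otimes 12n}$ such that, for every state $\rho$ on $\H$ and every $\B\subset\Y$,
\begin{equation}\label{eqn:main}
 \Tr\rho^{\otimes 12n}M_\B\le e^{-L}+2e^{L}\,[N_\B]_{\rho,\,3600L}.
\end{equation}
\end{thm}

The POVM depends neither on $\rho$ nor on $\B$, and neither $\dim\H$ nor $|\Y|$ enters the bound. The robust expectation in \eqref{eqn:main} cannot be replaced by the ordinary one, as the following example shows.

\begin{example}
Let $n=1$ and $\H=\C^2$. For a small $\alpha>0$, let $\phi_\pm:=(\cos\alpha,\pm\sin\alpha)$ and $N_\pm:=\frac12(I-\proj{\phi_\mp})$. Then $N_++N_-={\rm diag}(\sin^2\alpha,\cos^2\alpha)$, so we may take $e^{-L}=\sin^2\alpha$. Under $\phi_\pm$ the outcome $\mp$ never occurs. If \eqref{eqn:main} held without defects, twelve copies would discriminate $\phi_+$ from $\phi_-$ with error at most $\sin^2\alpha$. This is impossible as $\alpha\to0$.
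\end{example}

The rest of this section is devoted to the proof. By Lemma \ref{lem:purification}, it is enough to construct a POVM on $\Sym_m$, for some $m\le12n$, that satisfies the bound at $\psi^{\otimes m}$ for every purification $\psi$ of $\rho$. From now on, $N_y$ denotes the compression of $N_y$ to $\Sym_n$, and $\Omega:=N_\Y$. Thus $e^{-L}I\le\Omega\le I$ on $\Sym_n$.

\subsection{Normalizers and witnesses}

The obvious candidate $\Omega^{-1/2}N_y\Omega^{-1/2}$ is hard to control, because $\Omega^{-1/2}$ may create many defects. We therefore allow more general normalizations, and we keep some extra copies on which the damage can be inspected.

\begin{defn}
An {\em $(m,s)$-normalizer} is a linear map $K:\Sym_m\to\Sym_{n+s}\otimes\E$, where $\E$ is an auxiliary Hilbert space, such that
\[
 K^*\Omega K=I.
\]
Here $\Omega$ acts on the first $n$ output copies. The other $s$ output copies are called {\em witnesses}.
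\end{defn}

A normalizer defines the POVM $M_y:=K^*N_yK$ on $\Sym_m$, and it satisfies $\|K\|^2\le e^L$.

To inspect the witnesses without knowing $\psi$, we use the following experiment. Let $k\le s$, and let $\xi\in\Sym_{m+k}$ be a unit vector. Apply the isometry $\Omega^{1/2}K$ to the first $m$ copies, and call the untouched $k$ copies {\em references}. Pair each reference with a different witness. On each pair, measure the projection onto the antisymmetric subspace, and call the outcome $1$ a {\em mismatch}. The vector $\Omega^{1/2}K\xi$ is invariant under permutations of the witnesses and under permutations of the references. Hence the choice of the pairs is immaterial, and the $k$ outcomes are exchangeable.

\begin{defn}
A normalizer is {\em $(k,\tau,\beta)$-stable} if, for every unit vector $\xi\in\Sym_{m+k}$, the probability of more than $\tau^2k$ mismatches among the $k$ pairs is at most $\beta$.
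\end{defn}

It is essential that this condition is uniform in $\xi$.

\subsection{A first normalizer}

\begin{lem}\label{lem:first}
For every $s\ge1$ there is an $(n+2s,s)$-normalizer that is $(k,\sqrt{11L/s},1/11)$-stable for all $1\le k\le s$.
\end{lem}

\begin{proof}
Let $\Omega_l$ be the compression of $\Omega\otimes I$ to $\Sym_{n+l}$, regarded as acting on the first $n+l$ copies. Then $e^{-L}I\le\Omega_l\le I$. Define
\[
 K\xi:=\left(s^{-1/2}(\Omega_l+\lambda)^{-1}\xi\right)_{s\le l<2s,\ \lambda>0}
 \in\Sym_{n+s}\otimes\K^{\otimes s}\otimes\C^s\otimes L^2(0,\infty)
\]
for $\xi\in\Sym_{n+2s}$. Since $\int_0^\infty\Omega_l(\Omega_l+\lambda)^{-2}d\lambda=I$, this is a normalizer.

Let $\xi\in\Sym_{n+2s+k}$ be a unit vector, and put $v_l:=(\Omega_l+\lambda)^{-1}\xi$. Let $A$ be the antisymmetric projection on a given witness and its reference. The probability that this pair mismatches is
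\[
 \frac1s\sum_{l=s}^{2s-1}\int_0^\infty\|A\,\Omega^{1/2}v_l\|^2\,d\lambda .
\]
The vector $v_l$ is symmetric in the copies that come after the first $n+l$. In the $l$th term we may therefore replace the reference by the copy numbered $n+l+1$. After this replacement $Av_{l+1}=0$. Since $A$ commutes with $\Omega$, we obtain
\[
 \|A\,\Omega^{1/2}v_l\|^2\le\langle v_l-v_{l+1},(\Omega+\lambda)(v_l-v_{l+1})\rangle
 =\langle\xi,v_l\rangle-\langle\xi,v_{l+1}\rangle .
\]
For the equality, note that $\langle w,(\Omega+\lambda)v_l\rangle=\langle w,\xi\rangle$ whenever $w$ is symmetric in the first $n+l$ copies. We have used this for $w=v_l$ and $w=v_{l+1}$, and once more with $l+1$ in place of $l$.

The integral of the right-hand side over $\lambda$ is $\langle\xi,\log\Omega_{l+1}\,\xi\rangle-\langle\xi,\log\Omega_l\,\xi\rangle$. The sum over $l$ telescopes and is at most $L$. Thus each pair mismatches with probability at most $L/s$, and Markov's inequality gives the assertion.
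\end{proof}

\subsection{Squaring the error probability}

We next reject the rare runs in which the witnesses are visibly damaged, and we normalize again. A rejection {\em probability} $\beta$ is repaired by a correction of {\em amplitude} $\beta$, so the error is squared.

\begin{lem}\label{lem:square}
Let $K$ be a $(k,\tau,\beta)$-stable $(m,s)$-normalizer with $\beta<1$. Let $k\le k'\le s-k$ and $u>0$. Then there is an $(m+k,s-k)$-normalizer that is $(k',\tau+2u,\beta')$-stable, where
\[
 \beta':=\left(\beta+\sqrt2\,e^{-ku^2/2}\right)^2 .
\]
\end{lem}

\begin{proof}
Pair the last $k$ witnesses with $k$ references, and let $P$ be the projection onto the event that at most $\tau^2k$ of these pairs mismatch. Absorbing the $2k$ copies involved into the auxiliary space, we obtain a map
\[
 \tilde K:=PK:\Sym_{m+k}\to\Sym_{n+s-k}\otimes\E'.
\]
Since $P$ commutes with $\Omega$, the stability of $K$ says that $W:=\tilde K^*\Omega\tilde K$ satisfies $(1-\beta)I\le W\le I$ on $\Sym_{m+k}$. Hence $K':=\tilde KW^{-1/2}$ is an $(m+k,s-k)$-normalizer, and
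\begin{equation}\label{eqn:correction}
 \|\Omega^{1/2}(K'-\tilde K)\|=\|W^{1/2}(W^{-1/2}-I)\|\le1-\sqrt{1-\beta}\le\beta .
\end{equation}

Let $\xi\in\Sym_{m+k+k'}$ be a unit vector. Pair the last $k'$ copies with $k'$ of the remaining witnesses, and let $P'$ be the projection onto the event that at most $(\tau+2u)^2k'$ of these new pairs mismatch. In the unit vector $\Omega^{1/2}K\xi$, the outcomes of all $k+k'$ pairs are exchangeable. Lemma \ref{lem:sampling} therefore gives
\[
 \|(I-P')\Omega^{1/2}\tilde K\xi\|^2=\|(I-P')P\,\Omega^{1/2}K\xi\|^2\le2e^{-ku^2}.
\]
Combining this with \eqref{eqn:correction}, we get $\|(I-P')\Omega^{1/2}K'\xi\|\le\sqrt{\beta'}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $h:=3600L$. If $h\ge n$, then $[N_\B]_{\rho,h}$ is the norm of $N_\B$ on $\Sym_n$, and the normalizer $K=\Omega^{-1/2}$ suffices. We therefore assume that $h<n$.

Let $J\ge0$ be the integer with $L\le2^J<2L$. For $0\le j\le J$, put
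\[
 k_j:=\left\lceil n\,2^{(j-J)/2}\right\rceil,\qquad
 u_j:=\sqrt{6\cdot2^j/k_j},\qquad
 \beta_j:=\tfrac14e^{-2^j}.
\]
Then $k_J=n$ and $\sum_{j<J}k_j\le n/(\sqrt2-1)+J\le3n$. Moreover,
\[
 \tfrac1{11}\le\beta_0,\qquad \sqrt2\,e^{-k_ju_j^2/2}\le\beta_j,\qquad (2\beta_j)^2=\beta_{j+1}.
\]
We start from Lemma \ref{lem:first} with $s=4n$ and $k=k_0$. We then apply Lemma \ref{lem:square} with $(k,k',u)=(k_j,k_{j+1},u_j)$ for $j=0,\dots,J-1$. There are enough witnesses because $\sum_{j\le J}k_j\le4n$. The result is a normalizer $K$ with $m\le9n+3n$ input copies and at least $n$ witnesses. It is $(n,\tau,e^{-L}/4)$-stable, where
\[
 \tau=\sqrt{\frac{11L}{4n}}+2\sum_{j<J}u_j
 \le\sqrt{\frac{11L}{4n}}+2\sqrt{\frac{12L}{n}}\sum_{i\ge1}2^{-i/4}
 \le39\sqrt{\frac Ln}.
\]

Let $\psi$ be a purification of $\rho$, and put $v:=K\psi^{\otimes m}$. Then $\|v\|^2\le e^L$, and $v$ is symmetric in the $2n$ copies formed by the first $n$ output copies and $n$ of the witnesses. Let $\N_1$ and $\N_2$ count the defects in these two blocks, and put
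\[
 \Pi_1:=\one[\N_1\le h],\qquad \Pi_2:=\one[\N_2\le2\tau^2n].
\]
The projection $\Pi_2$ commutes with every $N_y$.

We apply the stability of $K$ to $\xi=\psi^{\otimes(m+n)}$. When a reference is in the state $\psi$, a mismatch corresponds to the operator $Q_\psi/2$ on its witness. Given $\N_2$, the number of mismatches is thus binomial with parameters $\N_2$ and $1/2$. It is at least $\N_2/2$ with probability at least $1/2$. Consequently,
\begin{equation}\label{eqn:witness}
 \langle v,N_\B(I-\Pi_2)v\rangle\le\|(I-\Pi_2)\Omega^{1/2}v\|^2\le\tfrac12e^{-L}.
\end{equation}

On the other hand, the $2n$ outcomes obtained by measuring $Q_\psi$ on each copy in $v/\|v\|$ are exchangeable. Since $\sqrt h-\sqrt{2\tau^2n}\ge2\sqrt{5L}$, Lemma \ref{lem:sampling} gives
\[
 \|(I-\Pi_1)\Pi_2v\|^2\le2e^{-5L}\|v\|^2\le2e^{-4L}.
\]
By Definition \ref{def:robust}, $\|N_\B^{1/2}\Pi_1\|^2=[N_\B]_{\rho,h}$. Therefore
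\begin{equation}\label{eqn:base}
 \langle v,N_\B\Pi_2v\rangle
 \le2\|N_\B^{1/2}\Pi_1\Pi_2v\|^2+2\|(I-\Pi_1)\Pi_2v\|^2
 \le2e^L[N_\B]_{\rho,h}+4e^{-4L}.
\end{equation}
Adding \eqref{eqn:witness} and \eqref{eqn:base}, and using $4e^{-4L}\le\frac12e^{-L}$, we arrive at \eqref{eqn:main}. \qed

\section{From tests to estimators}\label{sec:tests}

Suppose that each candidate answer $y$ comes with a test $V_y$, which should accept $y$ when it is right and reject it when it is wrong. The tests need not commute. The following theorem finds an answer that passes its test. The additional outcome $\bot$ means that no answer was found.

\begin{thm}\label{thm:selection}
Let $L\ge1$ and $h:=10^4L$. Let $\{V_y\}_{y\in\Y}$ be a finite family of operators on $\H^{\otimes n}$ such that $0\le V_y\le I$ and $\|V_\Y\|\le e^L$. Then there is a measurement on $\H^{\otimes12n}$, with outcome $\hat y\in\Y\cup\{\bot\}$, such that for every state $\rho$ and every $\B\subset\Y$,
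\begin{align}
 P_\rho(\hat y\in\B)&\le e^{-L}+2e^L\,[V_\B]_{\rho,h},\label{eqn:sound}\\
 P_\rho(\hat y=\bot)&\le5e^{-L}+4\min_{y\in\Y}\,[I-V_y]_{\rho,h}.\label{eqn:complete}
\end{align}
\end{thm}

\begin{proof}
Let $E:=\one[V_\Y<e^{-L}]$, and put
\[
 N_y:=\tfrac12e^{-L}V_y,\qquad N_\bot:=\tfrac12e^{-2L}E.
\]
The sum of these operators lies between $\frac12e^{-2L}I$ and $I$. We apply Theorem \ref{thm:main} with $L':=2L+\log2$, noting that $3600L'\le h$. This gives \eqref{eqn:sound} and
\[
 P_\rho(\hat y=\bot)\le e^{-L}+2[E]_{\rho,h}.
\]
For every $y$ we have $\|EV_y\|^2\le\|EV_\Y E\|\le e^{-L}$. Hence, for a unit vector $\xi$,
\[
 \|E\xi\|^2\le2\|EV_y\xi\|^2+2\|(I-V_y)\xi\|^2\le2e^{-L}+2\langle\xi,(I-V_y)\xi\rangle.
\]
This proves \eqref{eqn:complete}.
\end{proof}

The condition $\|V_\Y\|\le e^L$ always holds if $|\Y|\le e^L$. It is much weaker than that when tests for distant candidates exclude one another. This is how local entropy will take the place of cardinality in the next section.

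\section{The Le Cam--Birg\'e theorem}\label{sec:LCB}

We equip the states on $\H$ with the Bures distance
\[
 b(\rho,\sigma):=\sqrt{2-2F(\rho,\sigma)},\qquad F(\rho,\sigma):=\Tr\sqrt{\sqrt\sigma\rho\sqrt\sigma}.
\]
For commuting states this is the Hellinger distance. By a {\em model} we mean an arbitrary nonempty set $\M$ of states.

\begin{defn}
The {\em local entropy} $H(x)$ of $\M$ is the logarithm of the least integer $k$ such that every subset of $\M$ of diameter at most $2x$ is a union of $k$ sets of diameter at most $x$. We put
\[
 \Gamma(r):=\sup_{x\ge r}\frac{H(x)}{x^2},\qquad D(r):=\sup_{x\ge r}H(x).
\]
\end{defn}

Up to the base of the logarithm, $D(r)$ is the dimension introduced by Le Cam \cite{LeCam}. Clearly $\Gamma(r)\le D(r)/r^2$.

\begin{thm}[Quantum Le Cam--Birg\'e theorem]\label{thm:LCB}
There is a universal constant $C$ such that the following holds for every model $\M$, every $0<r\le1$, and every $0<\delta\le1/2$.
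\begin{itemize}
\item[{\rm(a)}] If $n\ge C\left(\Gamma(r)+r^{-2}\log(1/\delta)\right)$, there is an $\M$-valued estimator $\hat\sigma$ on $n$ copies such that
\[
 P_\rho\left(b(\rho,\hat\sigma)>84r\right)\le\delta
\]
for every state $\rho$ with $b(\rho,\M)\le r$.
\item[{\rm(b)}] If $n\ge Cr^{-2}\left(D(r)+\log(1/\delta)\right)$, there is an $\M$-valued estimator $\hat\sigma$ on $n$ copies such that
\[
 P_\rho\left(b(\rho,\hat\sigma)>168\max\{r,b(\rho,\M)\}\right)\le\delta
\]
for every state $\rho$.
\end{itemize}
\end{thm}

We need a robust test between two states $\sigma$ and $\sigma'$. When both are faithful, let $R$ be the square-root likelihood ratio of \cite{FY20}, that is, the positive operator with $\sigma'=R\sigma R$. Our test statistic is then $(R-I)(R+I)^{-1}$. Its properties are summarized in the next lemma, which is proved in Appendix \ref{app:proofs}. From here on, $\kappa:=1/1300$.

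\begin{lem}\label{lem:test}
To each pair of states $\sigma,\sigma'$ one can assign an observable $T_{\sigma\sigma'}=-T_{\sigma'\sigma}$ such that $G_{\sigma\sigma'}:=\exp\bigl(T_{\sigma\sigma'}^{(n)}/50\bigr)$ satisfies
\[
 [G_{\sigma\sigma'}]_{\rho,h}\le\exp\left(h-2\kappa n\,b(\sigma,\sigma')^2\right)
\]
for all $n$ and $h$, whenever $b(\rho,\sigma)\le b(\sigma,\sigma')/20$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:LCB}]
We first construct a measurement on $O(\Gamma(r)+r^{-2}\log(1/\delta))$ copies, with outcome $\hat\sigma\in\M\cup\{\bot\}$, that has the following two properties. For every state $\rho$, with $\bar r:=\max\{r,b(\rho,\M)\}$,
\begin{itemize}
\item[(i)] $P_\rho(\hat\sigma\ne\bot\mbox{ and }b(\rho,\hat\sigma)>84\bar r)\le\delta/2$;
\item[(ii)] $P_\rho(\hat\sigma=\bot)\le\delta/2$ if $b(\rho,\M)\le r$.
\end{itemize}

Let $c:=10^{-8}$ and $r_0:=80r$. Let $n$ be the least positive integer such that
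\[
 cn\ge\tfrac43\Gamma(r)\qquad\mbox{and}\qquad L:=2cnr_0^2\ge\log(12/\delta).
\]
Let $\Y$ be a maximal subset of $\M$ whose points are at mutual distances greater than $2r$. It is finite, and every point of $\M$ is within $2r$ of it. We write $b_{yz}:=b(y,z)$.

Consider a ball of radius $x\ge r_0$. We subdivide its intersection with $\M$ at the scales $x,x/2,x/4,\dots$ until the pieces have diameter at most $2r$. All the scales used exceed $r$, and each final piece contains at most one point of $\Y$. Hence
\[
 |\{z\in\Y\mid b_{yz}\le x\}|\le\exp\left(\tfrac43\Gamma(r)x^2\right)\le e^{cnx^2}\qquad(y\in\Y,\ x\ge r_0).
\]
Summing over the shells $2^kr_0<b_{yz}\le2^{k+1}r_0$, we obtain
\begin{equation}\label{eqn:shells}
 \sum_{z:\,b_{yz}>r_0}e^{-\kappa nb_{yz}^2}\le\sum_{k\ge0}e^{-4^k\kappa nr_0^2/2}\le2e^{-19000L}.
\end{equation}

Now define
\[
 V_y:=\Bigl(I+\sum_{z:\,b_{yz}>r_0}e^{\kappa nb_{yz}^2}G_{yz}\Bigr)^{-1}.
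\]
This is a noncommutative version of the event that $y$ wins all of its tests. Suppose that $b_{yz}>r_0$. Since $G_{zy}=G_{yz}^{-1}$ and inversion reverses the operator order,
\begin{equation}\label{eqn:opposite}
 V_y\le e^{-\kappa nb_{yz}^2}G_{zy},\qquad V_z\le e^{-\kappa nb_{yz}^2}G_{yz}.
\end{equation}
It follows that
\[
 \|V_y^{1/2}V_z^{1/2}\|\le\|V_y^{1/2}G_{yz}^{1/2}\|\,\|G_{zy}^{1/2}V_z^{1/2}\|\le e^{-\kappa nb_{yz}^2}.
\]
The operator $V_\Y$ has the same norm as the block matrix $[V_y^{1/2}V_z^{1/2}]_{y,z}$. The Schur test and \eqref{eqn:shells} therefore give
\[
 \|V_\Y\|\le\max_y\sum_z\|V_y^{1/2}V_z^{1/2}\|\le e^{L/2}+1\le e^L.
\]
Thus Theorem \ref{thm:selection} applies, with $h=10^4L$.

Given $\rho$, choose $y_*\in\Y$ with $b(\rho,y_*)\le4\bar r$, and let $\B:=\{y\in\Y\mid b_{yy_*}>80\bar r\}$. By \eqref{eqn:opposite}, Lemma \ref{lem:test}, and \eqref{eqn:shells},
\[
 [V_\B]_{\rho,h}\le\sum_{y\in\B}[G_{y_*y}]_{\rho,h}\le2e^{h-19000L}\le e^{-3L}.
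\]
Hence \eqref{eqn:sound} gives $P_\rho(\hat\sigma\in\B)\le2e^{-L}$, which proves (i). If $\bar r=r$, then $b(\rho,y_*)\le r_0/20$. Since $I-(I+X)^{-1}\le X$ for $X\ge0$, the same estimates give
\[
 [I-V_{y_*}]_{\rho,h}\le\sum_{z:\,b_{y_*z}>r_0}e^{\kappa nb_{y_*z}^2}[G_{y_*z}]_{\rho,h}\le e^{-3L}.
\]
Hence \eqref{eqn:complete} gives $P_\rho(\hat\sigma=\bot)\le6e^{-L}$, which proves (ii).

Part (a) follows by replacing $\bot$ with any point of $\M$.

For part (b), we run the above measurement on disjoint samples with parameters $2^jr$ and $2^{-j-1}\delta$, for all $j\ge0$ such that $2^jr\le1$. The total number of copies is of order
\[
 \sum_{j\ge0}4^{-j}r^{-2}\left(D(r)+\log(1/\delta)+j+1\right)=O\left(r^{-2}(D(r)+\log(1/\delta))\right).
\]
We report the outcome of the smallest $j$ that does not return $\bot$, and any point of $\M$ if there is none. Let $j_*$ be the least $j\ge0$ with $2^jr\ge b(\rho,\M)$, so that $2^{j_*}r\le2\bar r$. If $2^{j_*}r>1$, there is nothing to prove, because $b\le\sqrt2$. Otherwise we use (i) for all $j\le j_*$ and (ii) for $j_*$. Except with probability $\delta$, the reported state is within $84\cdot2^{j_*}r\le168\bar r$ of $\rho$.
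\end{proof}

As in classical statistics, a converse holds when the relative entropy is comparable to the squared distance. We write $S(\rho\|\sigma):=\Tr\rho(\log\rho-\log\sigma)$.

\begin{thm}\label{thm:lower}
Let $0<r\le1$ and $0<\delta\le1/10$. Suppose that an estimator on $n$ copies satisfies $P_\rho(b(\rho,\hat\sigma)>r/4)\le\delta$ for all $\rho\in\M$.
\begin{itemize}
\item[{\rm(a)}] If $S(\rho\|\sigma)\le A\,b(\rho,\sigma)^2$ for all $\rho,\sigma\in\M$, then $n\ge\Gamma(r)/(10A)$.
\item[{\rm(b)}] If $\M$ contains two states whose distance lies in $(r/2,r]$, then $n\ge\log(1/(4\delta))/(2r^2)$.
\end{itemize}
The hypothesis of {\rm(a)} holds with $A=4\chi^2$ if $\chi^{-1}I\le(\dim\H)\,\rho\le\chi I$ for all $\rho\in\M$.
\end{thm}

The proof is the standard one and is given in Appendix \ref{app:proofs}. We call a model {\em well-conditioned} if it satisfies the last condition with a fixed $\chi$. Theorems \ref{thm:LCB} and \ref{thm:lower} show that the sample complexity of a connected well-conditioned model of diameter greater than $r$ is
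\[
 \sup_{x\ge r}\frac{H(x)}{x^2}+\frac{\log(1/\delta)}{r^2},
\]
up to a factor depending only on $\chi$ and a universal factor in the accuracy. No convexity, smoothness, or regularity of $H$ is needed. The formula is the classical one, so for these models noncommutativity affects the sample complexity only through the metric and the constants.

\section{Applications}\label{sec:applications}

\subsection{Hypothesis selection}

Many classical procedures minimize a maximum of empirical averages. They can all be carried out on quantum data with the classical number of samples.

\begin{thm}\label{thm:minimax}
Let $\{A_{yz}\}_{y\in\Y,\,z\in\Z}$ be a finite family of observables on $\H$ with $\|A_{yz}\|\le1$, and put $m:=|\Y||\Z|$. For $0<\e\le1$ and $0<\delta\le1/2$, there is a measurement on $O(\e^{-2}\log(m/\delta))$ copies whose outcome $\hat y\in\Y$ satisfies, for every state $\rho$,
\[
 \max_z\Tr\rho A_{\hat yz}\le\min_y\max_z\Tr\rho A_{yz}+\e
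\]
with probability at least $1-\delta$.
\end{thm}

The proof, in Appendix \ref{app:proofs}, first estimates the optimal value and then applies Theorem \ref{thm:selection}. Let $d(\rho,\sigma):=\frac12\|\rho-\sigma\|_1$ denote the trace distance.

\begin{cor}\label{cor:HS}
Given states $\sigma_1,\dots,\sigma_m$, there is a measurement on $O(\e^{-2}\log(m/\delta))$ copies whose outcome $\hat y$ satisfies, for every state $\rho$,
\[
 d(\rho,\sigma_{\hat y})\le3\min_yd(\rho,\sigma_y)+\e
\]
with probability at least $1-\delta$.
\end{cor}

\begin{proof}
We follow the classical minimum distance argument \cite{Yatracos,DevroyeLugosi}. Put $E_{yz}:=\one[\sigma_y-\sigma_z>0]$ and $A_{yz}:=(\Tr\sigma_yE_{yz})I-E_{yz}$. Let $\sigma_{y_*}$ be a nearest hypothesis, at distance $\eta$ from $\rho$. Then $\max_z\Tr\rho A_{y_*z}\le\eta$. On the event in Theorem \ref{thm:minimax},
\[
 d(\sigma_{\hat y},\sigma_{y_*})=\Tr\rho A_{\hat yy_*}+\Tr(\rho-\sigma_{y_*})E_{\hat yy_*}\le2\eta+\e.
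\]
The triangle inequality completes the proof.
\end{proof}

This order in $m$, $\e$ and $\delta$ cannot be improved even for commuting states.

\begin{rem}
The same proof applies to the learning problem of \cite{ChungLin}. There one observes an input $x$, drawn from an unknown distribution on a finite set, together with an output state $\rho(x)$. The hypotheses are $m$ maps $x\mapsto\sigma_y(x)$. Taking $A_{yz}$ to be the direct sum over $x$ of the observables above, we obtain Corollary \ref{cor:HS} with $d$ replaced by its average over the input distribution.
\end{rem}

\subsection{Parametric models}

\begin{example}[Gibbs states]
Let $X_1,\dots,X_p$ be observables of norm at most one on a system of any size. Let $\M$ consist of the states $\rho_\theta\propto\exp(-\sum_i\theta_iX_i)$ with $\|\theta\|_\infty\le\beta$. From $b^2\le S$ and $d\le b$ we get
\[
 2b(\rho_\theta,\rho_{\theta'})^2\le S(\rho_\theta\|\rho_{\theta'})+S(\rho_{\theta'}\|\rho_\theta)
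 =\sum_i(\theta_i'-\theta_i)\Tr(\rho_\theta-\rho_{\theta'})X_i
 \le2b(\rho_\theta,\rho_{\theta'})\|\theta-\theta'\|_1 .
\]
Covering the parameter set by cubes of side $x/p$, we find $H(x)\le p\log(1+2\beta p/x)$. By Theorem \ref{thm:LCB}(b),
\[
 O\left(\frac{p\log(1+2\beta p/r)+\log(1/\delta)}{r^2}\right)
\]
copies suffice at any temperature, with no locality assumption, and also under misspecification.
\end{example}

\begin{example}[Low rank]
Let $\M$ consist of the states of rank at most $k$ on $\C^q$. Write them as $BB^*$ with $B\in\C^{q\times k}$. The Bures distance is the least Hilbert--Schmidt distance between such factors. A subset of diameter $2x$ therefore lifts into a Euclidean ball of radius $2x$, which is covered by $9^{2kq}$ balls of radius $x/2$. Hence $D(r)\le5kq$, and $O(r^{-2}(kq+\log(1/\delta)))$ copies suffice. For correctly specified models this recovers the known optimal bound for tomography \cite{PSTW}.
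\end{example}

\subsection{Strong consistency}

Theorem \ref{thm:LCB} provides the preliminary estimator that two-step procedures require. It also gives a strongly consistent collective scheme with a bound that is uniform in time.

\begin{cor}
Suppose that $H(x)\le D$ for all $x>0$, and let $0<\delta\le1/2$. There is a sequential measurement scheme that produces an estimate $\hat\sigma_n$ from the first $n$ copies, for each $n\ge1$, with the following property. For every state $\rho$, with probability at least $1-\delta$,
\[
 b(\rho,\hat\sigma_n)^2\le C\left(b(\rho,\M)^2+\frac{D+\log\log(n+2)+\log(1/\delta)}{n}\right)\qquad\mbox{for all }n,
\]
where $C$ is universal. If $\rho\in\M$, then $\hat\sigma_n\to\rho$ almost surely.
\end{cor}

\begin{proof}
Divide the copies into consecutive blocks of sizes $2^k$, $k\ge0$. Apply Theorem \ref{thm:LCB}(b) to the $k$th block with $\delta_k:=\delta/(2(k+1)^2)$, taking $r^2$ to be a constant multiple of $2^{-k}(D+\log(1/\delta_k))$. If this exceeds $1$, any estimate will do. At time $n$, report the estimate from the last completed block, which has more than $n/4$ copies. Since $\sum_k\delta_k<\delta$, the union bound and the Borel--Cantelli lemma give the two assertions.
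\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have shown that postselection on an event of probability $e^{-L}$ can be traded for robustness against $O(L)$ defects (Theorem \ref{thm:main}). This makes the method of tests available in quantum statistics (Theorem \ref{thm:selection}), and with it the global half of Le Cam's theory, including its exponential error bounds (Theorems \ref{thm:LCB} and \ref{thm:lower}).

Our results have clear limits. The constants are large, and we make no claim about computational efficiency. The estimators depend on the prescribed confidence level, and the copies are assumed to be identically prepared. Of the questions raised in \cite{FY20}, we have treated global localization and strong consistency, but not the efficiency of the second step.

We also have not settled whether all the expectations of $m$ given observables can be estimated from $O(\e^{-2}\log m)$ copies. Theorem \ref{thm:selection} does not give this, because the number of distinct answers can be exponential in $m$. It would be interesting to find a version of Theorem \ref{thm:main} in which the disturbance is measured separately for each observable, rather than by the total number of defects.

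\appendix

\section{Purification and sampling}\label{app:aux}

The first lemma is the form of random purification \cite{TWZ} that we need. We include a proof for completeness.

\begin{lem}\label{lem:purification}
For every POVM $\{M_y\}$ on $\Sym_m$ there is a POVM $\{M'_y\}$ on $\H^{\otimes m}$ such that
\[
 \Tr\rho^{\otimes m}M_y'=\int\langle\psi_U^{\otimes m},M_y\,\psi_U^{\otimes m}\rangle\,dU
\]
for every state $\rho$. Here $\psi$ is a purification of $\rho$, $\psi_U:=(I\otimes U)\psi$, and $dU$ is the Haar probability measure on the unitary group of $\H'$.
\end{lem}

\begin{proof}
After averaging, we may assume that $M_y$ commutes with every $(I\otimes U)^{\otimes m}$. Consider the unital $*$-homomorphism $\pi(X):=(X\otimes I)|_{\Sym_m}$, defined on the permutation invariant operators on $\H^{\otimes m}$. It is injective, because $\Sym_m$ contains a tensor power of a maximally entangled vector.

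Extend $M_y$ by zero to $\K^{\otimes m}$. By Schur--Weyl duality, $M_y=\sum_gX_g\otimes P'_g$, where the operators $P'_g$ permute the copies of $\H'$. On $\Sym_m$, the operator $P'_g$ acts as the inverse permutation $P_g^{-1}$ of the copies of $\H$. Hence $M_y$ is the compression to $\Sym_m$ of $X\otimes I$, where $X:=\sum_gX_gP_g^{-1}$. Averaging $X$ under conjugation by permutations does not change this compression. Thus $M_y=\pi(M_y')$ for some $M_y'$. Since $\pi$ is an injective unital $*$-homomorphism, $\{M_y'\}$ is a POVM, and it has the required property.
\end{proof}

\begin{lem}\label{lem:sampling}
Consider $k+k'$ exchangeable random variables with values in $\{0,1\}$. Let $p$ be the mean of the first $k$, and let $p'$ be the mean of the others. Then, for $u>0$,
\[
 P\left(\sqrt{p'}-\sqrt p>2u\right)\le2e^{-\min\{k,k'\}u^2}.
\]
\end{lem}

\begin{proof}
Condition on the overall mean $\bar p$. Each block is then a sample without replacement. By Hoeffding's inequality \cite[Theorems 1 and 4]{Hoeffding}, the mean of such a sample of size $l$ deviates from $\bar p$ to $q$ or beyond with probability at most $e^{-l\,{\rm kl}(q\|\bar p)}$. Here ${\rm kl}$ is the binary relative entropy, which satisfies ${\rm kl}(q\|\bar p)\ge(\sqrt q-\sqrt{\bar p})^2$. The event in question implies that $\sqrt{p'}-\sqrt{\bar p}>u$ or $\sqrt{\bar p}-\sqrt p>u$.
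\end{proof}

\section{Proofs}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:bernstein}]
Put $\mu:=\Tr\rho T$, $v:=\Tr\rho T^2$, $G:=e^{\lambda T}$, and $Z:=\proj\psi+e^{-1/2}Q_\psi$. Since $Z^{\otimes n}=e^{-\N_\psi/2}$, a unit vector with at most $h$ defects has the form $Z^{\otimes n}\zeta$ with $\|\zeta\|^2\le e^h$. Therefore
\[
 [G^{\otimes n}]_{\rho,h}\le e^h\|ZGZ\|^n.
\]
Write $ZGZ$ as a block matrix relative to $\C\psi\oplus\psi^\perp$. Its corner entry $a:=\Tr\rho G$ satisfies
\[
 e^{-1/4}\le a\le1+\lambda\mu+\lambda^2v.
\]
The other diagonal block is at most $e^{-3/4}\le a-0.3$. The off-diagonal block is a vector $w$ with
\[
 \|w\|^2\le e^{-1}\|(G-I)\psi\|^2\le0.48\,\lambda^2v,
\]
because $(e^x-1)^2\le1.3x^2$ for $|x|\le1/4$. It follows that
\[
 \|ZGZ\|\le a+\|w\|^2/0.3\le\exp(\lambda\mu+3\lambda^2v).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:test}]
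There is an orthonormal basis $\{e_x\}$ in which the diagonals $p$ of $\sigma$ and $q$ of $\sigma'$ satisfy $\sum_x\sqrt{p_xq_x}=F(\sigma,\sigma')$ \cite{FuchsCaves}. Indeed, for faithful states an eigenbasis of $R$ has this property, since $\Tr\sigma R=F(\sigma,\sigma')$. The general case follows by compactness of the set of bases. Fix one such basis for each unordered pair, and put
\[
 s_x:=\sqrt{p_x}+\sqrt{q_x},\qquad t_x:=\frac{\sqrt{q_x}-\sqrt{p_x}}{s_x},\qquad T_{\sigma\sigma'}:=\sum_xt_x\proj{e_x},
\]
with $t_x:=0$ if $s_x=0$. This is the test function of \cite{BaraudBirge}. It is antisymmetric in the pair, and $|t_x|\le1$.

Let $B:=b(\sigma,\sigma')$. We have $\sum s_x^2t_x=0$, $\sum s_x^2t_x^2=B^2$, and $\sqrt{p_x}=s_x(1-t_x)/2$. Hence
\[
 \sum_xp_xt_x=\frac14\sum_xs_x^2(t_x^3-2t_x^2)\le-\frac{B^2}{4},\qquad\sum_xp_xt_x^2\le B^2.
\]
Let $f$ be the diagonal of $\rho$. By the monotonicity of fidelity, $\|\sqrt f-\sqrt p\|_2\le b(\rho,\sigma)\le B/20$. Thus $\|t\sqrt f\|_2\le1.05B$, and
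\[
 \Tr\rho T_{\sigma\sigma'}=\sum_xp_xt_x+\left\langle\sqrt f-\sqrt p,\;t(\sqrt f+\sqrt p)\right\rangle\le-0.1475B^2,
 \qquad\Tr\rho T_{\sigma\sigma'}^2\le1.1025B^2.
\]
Lemma \ref{lem:bernstein} with $\lambda=1/50$ now gives the exponent $h-0.0016\,nB^2\le h-2\kappa nB^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
(a) Let $x\ge r$ with $H(x)>0$. Some subset of $\M$ of diameter at most $2x$ is not a union of fewer than $e^{H(x)}$ sets of diameter at most $x$. It therefore contains $k\ge e^{H(x)}\ge2$ states at mutual distances greater than $x/2$. The estimator identifies each of them with probability at least $0.9$. Under the uniform prior, Fano's inequality shows that the mutual information is at least $0.9\log k-0.33\ge0.4\log k$. By the Holevo bound, it is at most the largest relative entropy between the $n$th tensor powers of these states, and hence at most $4Anx^2$. This proves (a).

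(b) The estimator gives a test between the two states with both error probabilities at most $\delta$. By the monotonicity and multiplicativity of fidelity,
\[
 e^{-nr^2}\le(1-r^2/2)^n\le2\sqrt\delta.
\]

For the last assertion, let $q:=\dim\H$. Choose factorizations $\rho=BB^*$ and $\sigma=B'B'^*$ with $\|B-B'\|_2=b(\rho,\sigma)$. Then $\|\rho-\sigma\|_2\le2\sqrt{\chi/q}\;b(\rho,\sigma)$. Since $S(\rho\|\sigma)\le\log\Tr\rho^2\sigma^{-1}$, we get
\[
 S(\rho\|\sigma)\le\Tr(\rho-\sigma)^2\sigma^{-1}\le\chi q\|\rho-\sigma\|_2^2\le4\chi^2b(\rho,\sigma)^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
Put $L:=\log(7m/\delta)$, $h:=10^4L$, and $\lambda:=\e/100$. Let $n$ be the least integer such that $\Lambda:=n\lambda\e\ge5\cdot10^4L$. We shall use $13n$ copies.

Write $v_y:=\max_z\Tr\rho A_{yz}$, and let $y_*$ attain $v_*:=\min_yv_y$. Define
\[
 G_y:=\sum_z\exp\bigl(\lambda A_{yz}^{(n)}\bigr).
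\]
For each $z$ we have $G_y^{-1}\le\exp(-\lambda A_{yz}^{(n)})$. Since $3n\lambda^2=0.03\Lambda$, Lemma \ref{lem:bernstein} gives, for every $g\ge0$,
\begin{equation}\label{eqn:G}
 [G_y]_{\rho,g}\le|\Z|\,e^{g+n\lambda v_y+0.03\Lambda},\qquad
 [G_y^{-1}]_{\rho,g}\le e^{g-n\lambda v_y+0.03\Lambda}.
\end{equation}

On the first $n$ copies we measure the observable $-(n\lambda)^{-1}\log\Xi$, where $\Xi:=\sum_yG_y^{-1}$. Call the result $\hat v$. We apply Markov's inequality to $\Xi$ and to $\Xi^{-1}\le G_{y_*}$, using \eqref{eqn:G} with $g=0$. This gives
\[
 P_\rho\left(|\hat v-v_*|>\e/4\right)\le2me^{-0.22\Lambda}.
\]

On the other $12n$ copies we apply Theorem \ref{thm:selection} to
\[
 V_y:=(I+aG_y)^{-1},\qquad a:=e^{-n\lambda(\hat v+\e/2)},
\]
and we replace $\bot$ by any element of $\Y$. Suppose that $|\hat v-v_*|\le\e/4$, and let $\B:=\{y\mid v_y>v_*+\e\}$. From $I-V_{y_*}\le aG_{y_*}$, $V_y\le a^{-1}G_y^{-1}$, and \eqref{eqn:G}, we obtain
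\[
 [I-V_{y_*}]_{\rho,h}\le me^{h-0.22\Lambda},\qquad[V_\B]_{\rho,h}\le me^{h-0.22\Lambda}.
\]
Since $m\le e^L$ and $0.22\Lambda-h\ge1000L$, the total probability of failure is at most $7e^{-L}\le\delta$.
\end{proof}

\end{document}
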